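\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\eps{\varepsilon}
\def\P{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cQ{\mathcal{Q}}
\def\Vol{\mathrm{Vol}}

\title{\textsf{How Many Random Points Determine\\ the Volume of a Convex Body?}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the volume of an unknown convex body in $\R^n$ can be estimated,
up to a small relative error, from $\exp(C \sqrt{n} \log n)$ independent points
drawn uniformly from the body. We also show that $\exp(c \sqrt{n \log n})$ points
do not suffice, and that $\exp(c\sqrt{n})$ points do not determine the volume
even up to a factor $\exp(c \sqrt{n})$. Here $c, C > 0$ are universal constants.
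The required number of points is therefore $\exp(n^{1/2 + o(1)})$.
This settles, up to a factor $\sqrt{\log n}$ in the exponent, the quantitative form
of a question of Lov\'asz, for which Eldan had obtained a lower bound $\exp(n^{\kappa})$
with a small constant $\kappa > 0$.
\end{abstract}

\section{Introduction}

Let $X_1, \ldots, X_N$ be independent points, distributed uniformly in a convex body
$K \subset \R^n$ about which nothing else is known. How large must $N$ be for these points
to reveal the volume of $K$? Lov\'asz asked whether a number polynomial in $n$ is enough.
Eldan \cite{El} answered in the negative: there is a small universal constant $\kappa > 0$ such that,
in high dimension, an approximation up to a constant factor requires
\begin{equation} \label{eq_eldan}
N \geq \exp(n^{\kappa}).
\end{equation}
We use $c, C, C_0$ for positive universal constants. The values of $c$ and $C$ need not be
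the same in different formulas.

\medskip
The bound (\ref{eq_eldan}) leaves open the actual number of points, and in particular whether it
is exponential in the dimension. All upper bounds known to us are at least exponential.
Estimating the volume by that of the convex hull of the sample cannot do better, since the convex hull of $N$ points in a
Euclidean ball occupies at most a fraction $N 2^{-n}$ of the ball \cite{Ele}.
Our purpose is to show that the answer is subexponential, and to identify the
exponent as $1/2$.

\medskip
Let us fix the terminology. A convex body is a compact convex set with non-empty interior.
We write $|\cdot|$ for the Euclidean norm, $B$ for the closed unit ball of $\R^n$, and $\Vol$ for volume.
An \emph{estimator based on $N$ points} is a measurable function $\hat{V} = \hat{V}(X_1, \ldots, X_N)$
with positive values. It may use additional independent randomness, and its running time is not restricted.
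Let $N(n, \eps)$ be the least $N$ for which some estimator satisfies
$$ \P \left\{ \left| \frac{\hat{V}}{\Vol(K)} - 1 \right| \leq \eps \right\} \geq \frac{2}{3}
\qquad \text{for every convex body } K \subset \R^n. $$
We prove the following two theorems.

\begin{thm} \label{thm_main}
Let $n \geq C$ and $e^{-cn} \leq \eps \leq 1/2$, and put $L = \log(n/\eps)$. Then
\begin{equation} \label{eq_main}
c \sqrt{n L} \ \leq \ \log N(n, \eps) \ \leq \ C \sqrt{n L \log (n/L)}.
\end{equation}
In particular, for $n^{-10} \leq \eps \leq 1/2$,
$$ \exp \left( c \sqrt{n \log n} \right) \ \leq \ N(n,\eps) \ \leq \ \exp \left( C \sqrt{n} \log n \right). $$
\end{thm}

\begin{thm} \label{thm_gap}
Let $n \geq C$ and $1 \leq N \leq \exp(c \sqrt{n})$. For every estimator based on $N$ points there is
a convex body $K \subset \R^n$ such that
$$ \P \left\{ \left| \log \frac{\hat{V}}{\Vol(K)} \right| \geq \frac{c \, n}{\log (nN)} \right\} > \frac{1}{3}. $$
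\end{thm}

Thus polynomially many points leave the volume undetermined up to a factor $\exp(cn / \log n)$.
As $\log N$ passes from $c \sqrt{n}$ to $C \sqrt{n} \log n$, the attainable accuracy improves from
no better than a factor $\exp(c \sqrt{n})$ to a factor $1 + n^{-10}$.
For comparison, when one may ask whether a given point belongs to $K$, the volume can be approximated
in randomized polynomial time, by the theorem of Dyer, Frieze and Kannan \cite{DFK}.
Volume estimation from random points in a fixed dimension, as $N \to \infty$, is studied by Baldin and Rei\ss\ \cite{BR}.
The harder task of recovering $K$ itself is considered by Goyal and Rademacher \cite{GR}, who proved a
lower bound $\exp(c \sqrt{n})$ for that task.

\medskip
Our proof resembles the argument by which Eldan and Klartag \cite{EK} obtained pointwise estimates for marginals:
both convolve with a small gaussian to gain regularity, estimate the resulting density pointwise,
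and use convexity to dispose of the gaussian. Here the object that we convolve is the Brenier map from
the gaussian measure to $K$. In Section \ref{sec2} we show that the convolved map is close to a polynomial of
degree about $\sqrt{n}$, that it still takes values in $K$, and that it pushes the gaussian measure forward to a density
which is nowhere larger than about $e^{\sqrt{n}} / \Vol(K)$. This gives a family of densities, independent of $K$,
one member of which lives almost entirely in $K$. For any probability density $f$,
\begin{equation} \label{eq_recip}
\EE f(X_1) = \frac{1}{\Vol(K)} \int_K f \ \leq \ \frac{1}{\Vol(K)}.
\end{equation}
Hence $1 / \Vol(K)$ is nearly the maximum of $\EE f(X_1)$ over the family, and in Section \ref{sec3} we
estimate this maximum from the sample. The lower bounds are proved in Section \ref{sec4}.
There, as in \cite{EK}, averaging over rotations reduces the problem to a function of the radius.

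\medskip
Several ingredients come from other sources. The identity in (\ref{eq_recip}) underlies the
reciprocal importance sampling estimator of Gelfand and Dey \cite{GD}. The use of the concavity of the determinant
for transport maps goes back to McCann \cite{Mc}. Hermite expansions of degree about $\sqrt{n}$ were used by Klivans,
O'Donnell and Servedio \cite{KOS} to learn convex sets from labelled gaussian samples.
The scheme of the lower bound, in which random pieces are deleted from a ball so that two bodies of different volumes
have the same radial profile, is Eldan's \cite{El}; see also the random polytopes of Nazarov \cite{Naz}.
Our contribution to that part is a choice of the deleted pieces which gives the correct exponent.

\section{Convolved transport maps are nearly polynomial}
\label{sec2}

Let $\gamma(z) = (2\pi)^{-n/2} e^{-|z|^2/2}$, and let $Z, Z'$ be independent random vectors in $\R^n$ with density $\gamma$.
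For $s > 0$ and a function $\Psi$ on $\R^n$, scalar or vector valued, the Ornstein--Uhlenbeck semigroup is given by
$$ P_s \Psi(z) = \EE \, \Psi \left( e^{-s} z + \sqrt{1 - e^{-2s}} \, Z' \right). $$
Up to a dilation of the variable, this is convolution with a gaussian of variance $1 - e^{-2s}$.

\medskip
Let $K \subset \R^n$ be a convex body. We use the theorems of Brenier \cite{Br} and McCann \cite{Mc}
in the following form, see \cite[Theorems 2.12 and 4.8]{V}.
There is a convex function $\psi : \R^n \to \R$ such that $\Phi = \nabla \psi$ maps $Z$ to a random vector
distributed uniformly in $K$. Moreover,
\begin{equation} \label{eq_MA}
\det \nabla^2 \psi(z) = \Vol(K) \, \gamma(z) \qquad \text{for almost every } z \in \R^n,
\end{equation}
where $\nabla^2 \psi$ is the density of the absolutely continuous part of the distributional Hessian of $\psi$.
Our first lemma is a pointwise estimate for the density obtained when $\Phi$ is replaced by $P_s \Phi$.

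\begin{lem} \label{lem_point}
Let $s > 0$ and $\Phi_s = P_s \Phi$. Then $\Phi_s$ takes values in $K$, and the random vector $\Phi_s(Z)$
has a density which is bounded by $e^{2sn} / \Vol(K)$.
\end{lem}

\textbf{Proof:} Each value of $\Phi_s$ is an average of points of $K$, so it belongs to $K$.
The map $\Phi$ is bounded, and therefore $\Phi_s$ is smooth. Its derivative at $z$ is $e^{-s}$ times
the gaussian convolution of the distributional Hessian of $\psi$, evaluated at $e^{-s} z$.
That Hessian is a measure with values in the positive semi-definite matrices. Discarding its singular part, we get
$$ D \Phi_s(z) \ \geq \ e^{-s} P_s (\nabla^2 \psi)(z) $$
in the sense of symmetric matrices. The function $\log \det$ is increasing and concave on the positive definite matrices.
By Jensen's inequality and (\ref{eq_MA}),
$$ \log \det D \Phi_s(z) \ \geq \ -sn + \log \Vol(K) + P_s (\log \gamma)(z). $$
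Furthermore,
$$ P_s(\log \gamma)(z) = -\frac{n}{2} \log (2\pi) - \frac{e^{-2s} |z|^2 + (1 - e^{-2s}) n}{2} \ \geq \ \log \gamma(z) - sn. $$
Consequently, for every $z \in \R^n$,
\begin{equation} \label{eq_jac}
\det D \Phi_s(z) \geq e^{-2sn} \, \Vol(K) \, \gamma(z).
\end{equation}
In particular $D \Phi_s$ is positive definite everywhere, so $\Phi_s$ is a diffeomorphism onto an open set.
The density of $\Phi_s(Z)$ at the point $\Phi_s(z)$ equals $\gamma(z) / \det D\Phi_s(z)$,
and the lemma follows from (\ref{eq_jac}). \hfill $\square$

\medskip
The benefit of the convolution is that $\Phi_s$ has a short description.

\begin{lem} \label{lem_net}
Let $s > 0$ and $0 < \eta < R$, and let $k \geq s^{-1} \log (R/\eta)$ be an integer. There is a finite set
$\cQ$ of polynomial maps from $\R^n$ to $\R^n$, with
$$ \log \# \cQ \leq n \binom{n+k}{k} \log \frac{3R}{\eta}, $$
such that for every measurable $\Psi : \R^n \to R \cdot B$ there is $Q \in \cQ$ with
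$$ \EE \, | P_s \Psi(Z) - Q(Z) | \leq 2 \eta. $$
\end{lem}

\textbf{Proof:} We work in the Hilbert space of maps from $\R^n$ to $\R^n$ with the norm
$\| \Psi \| = (\EE |\Psi(Z)|^2)^{1/2}$. The polynomial maps of degree at most $k$ form a subspace
of dimension $D = n \binom{n+k}{k}$. Let $\Pi$ be the orthogonal projection onto it. The operator $P_s$ multiplies
Hermite polynomials of degree $j$ by $e^{-sj}$. Since $\| \Psi \| \leq R$,
$$ \| P_s \Psi - \Pi P_s \Psi \| \leq e^{-sk} R \leq \eta \qquad \text{and} \qquad \| \Pi P_s \Psi \| \leq R. $$
It remains to let $\cQ$ be an $\eta$-net in the ball of radius $R$ of this subspace.
By the usual volume comparison, there is such a net with at most $(3R/\eta)^D$ elements. \hfill $\square$

\section{Removing the Gaussian and testing}
\label{sec3}

Lemma \ref{lem_net} approximates maps, whereas we need to approximate densities. A second, much smaller, gaussian
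convolution converts one kind of approximation into the other. Convexity allows us to remove its effect by
a slight contraction of the body. For the time being we assume that
\begin{equation} \label{eq_round}
B \subseteq K \subseteq 10 n B.
\end{equation}

\begin{prop} \label{prop_family}
Let $1/n \leq s \leq 1/2$ and $0 < \delta \leq 1/8$. Put
\begin{equation} \label{eq_kH}
k = \left\lceil s^{-1} \log (80 n^3 / \delta^2) \right\rceil, \qquad H = e^{4sn}.
\end{equation}
There is a finite family $\cF$ of probability densities on $\R^n$, with
\begin{equation} \label{eq_size}
\log \# \cF \leq n \binom{n+k}{k} \log (240 n^3 / \delta^2),
\end{equation}
such that for every convex body $K$ satisfying (\ref{eq_round}) there is $f \in \cF$ with
\begin{equation} \label{eq_inside}
\int_K \min \left\{ f(x), \frac{H}{\Vol(K)} \right\} dx \geq 1 - \delta.
\end{equation}
\end{prop}

\textbf{Proof:} Set $\tau = \delta / (2 n^2)$, $\eta = \delta \tau / 4$ and $R = 10n$, so that $R / \eta = 80 n^3 / \delta^2$.
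Let $\cQ$ be the set from Lemma \ref{lem_net}. For $Q \in \cQ$ denote by $f_Q$ the density of
$$ (1-s) Q(Z) + \tau Z', $$
and let $\cF = \{ f_Q \, ; \, Q \in \cQ \}$. Then (\ref{eq_size}) holds.

Given $K$, let $\Phi_s$ be as in Lemma \ref{lem_point}, and let $g$ be the density of $(1-s) \Phi_s(Z) + \tau Z'$.
Convolution with a probability density does not increase the supremum, and $(1-s)^{-1} \leq e^{2s}$. Hence
\begin{equation} \label{eq_gsup}
\sup g \leq \frac{(1-s)^{-n} e^{2sn}}{\Vol(K)} \leq \frac{H}{\Vol(K)}.
\end{equation}
By convexity, $(1-s) K + s B \subseteq K$. Since $\Phi_s(Z) \in K$,
\begin{equation} \label{eq_gmass}
\int_K g \geq \P \{ \tau |Z'| \leq s \} \geq 1 - \frac{\tau^2 n}{s^2} \geq 1 - \frac{\delta}{2}.
\end{equation}
Choose $Q \in \cQ$ with $\EE |\Phi_s(Z) - Q(Z)| \leq 2 \eta$. The densities of $a + \tau Z'$ and $b + \tau Z'$
are at distance at most $|a - b| / \tau$ in $L^1$, because every directional derivative of $\gamma$ in a unit direction
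has $L^1$-norm $\sqrt{2/\pi}$. Conditioning on $Z$, we obtain
\begin{equation} \label{eq_gclose}
\int_{\R^n} |f_Q - g| \leq \frac{2 \eta}{\tau} = \frac{\delta}{2}.
\end{equation}
According to (\ref{eq_gsup}), we have $\min \{ f_Q, H / \Vol(K) \} \geq g - |f_Q - g|$.
Integrating over $K$ and using (\ref{eq_gmass}) and (\ref{eq_gclose}), we arrive at (\ref{eq_inside}). \hfill $\square$

\medskip
We cannot tell in advance which member of $\cF$ fits $K$. By (\ref{eq_recip}), however, a wrong member
can only underestimate $1 / \Vol(K)$, so we may try them all.

\begin{lem} \label{lem_test}
Let $s, \delta, H$ and $\cF$ be as in Proposition \ref{prop_family}, and let $J = \lceil n \log(10n) / \log (1 + \delta) \rceil$.
Suppose that
\begin{equation} \label{eq_N}
N \geq H^2 \delta^{-2} \log \left( 20 (J+1) \, \# \cF \right).
\end{equation}
Then there is an estimator based on $N$ points such that, for every convex body $K$ satisfying (\ref{eq_round}),
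$$ \P \left\{ 1 - 4 \delta \leq \frac{\hat{V}}{\Vol(K)} \leq 1 \right\} \geq \frac{9}{10}. $$
\end{lem}

\textbf{Proof:} Put $t_j = (1 + \delta)^j / \Vol(10 n B)$ for $j = 0, \ldots, J$. For $f \in \cF$ define
$$ S(f,j) = \frac{1}{N} \sum_{i=1}^N \min \left\{ \frac{f(X_i)}{t_j}, H \right\}. $$
Call $j$ \emph{accepted} if $S(f,j) \geq 1 - 3 \delta$ for some $f \in \cF$. Let $\hat{V} = 1/t_j$,
where $j$ is the largest accepted index, and let $\hat{V} = 1$ if there is none.

The summands in $S(f,j)$ are independent and lie in $[0,H]$. By Hoeffding's inequality,
$$ \P \{ |S(f,j) - \EE S(f,j)| > \delta \} \leq 2 \exp( -2 N \delta^2 / H^2 ). $$
In view of (\ref{eq_N}), with probability at least $9/10$ we have $|S(f,j) - \EE S(f,j)| \leq \delta$ for all $f$ and $j$ simultaneously.
Assume that this event occurs, and note that
\begin{equation} \label{eq_mean}
\EE S(f,j) = \frac{1}{t_j \Vol(K)} \int_K \min \{ f, H t_j \} \ \leq \ \frac{1}{t_j \Vol(K)}.
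\end{equation}
If $j$ is accepted, then (\ref{eq_mean}) gives $1 / (t_j \Vol(K)) \geq 1 - 4 \delta$.

On the other hand, by (\ref{eq_round}) there is an index $j_0$ with $1 \leq t_{j_0} \Vol(K) \leq 1 + \delta$.
For the density $f$ of (\ref{eq_inside}), the equality in (\ref{eq_mean}) shows that
$\EE S(f, j_0) \geq (1 - \delta)/(1 + \delta) \geq 1 - 2\delta$. Thus $j_0$ is accepted, and
$\hat{V} \leq 1 / t_{j_0} \leq \Vol(K)$. \hfill $\square$

\medskip
The assumption (\ref{eq_round}) is removed by a standard rounding step. We rely on \cite[Theorem 4.1]{KLS}:
if the uniform measure on $K$ has mean zero and identity covariance, then $B \subseteq K \subseteq (n+1) B$.

\begin{lem} \label{lem_round}
From $m = 1000 (n+1)^4$ independent uniform points in an arbitrary convex body $K \subset \R^n$ one can construct
an invertible affine map $A$ such that, with probability at least $9/10$, the body $A(K)$ satisfies (\ref{eq_round}).
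\end{lem}

\textbf{Proof:} Let $b = m^{-1} \sum X_i$ and $M = m^{-1} \sum X_i \otimes X_i$. The matrix $\Sigma = M - b \otimes b$
is almost surely invertible, and we set $A(x) = 2 \Sigma^{-1/2} (x - b)$.
If $K$ and the sample are replaced by their images under an invertible affine map, then $A(K)$ changes only by
an orthogonal transformation. We may therefore assume that $X_1$ has mean zero and identity covariance.
Then $\EE |b|^2 = n/m$, and in the Hilbert--Schmidt norm,
$\EE \| M - Id \|^2 \leq \EE |X_1|^4 / m \leq 10^{-3}$. By Markov's inequality, with probability at least $9/10$
both $|b|$ and $\| M - Id \|$ are at most $1/4$. In this case the eigenvalues of $\Sigma$ lie in $[1/2, 2]$, and
$\frac{3}{4} B \subseteq K - b \subseteq (n + \frac{5}{4}) B$. These inclusions imply (\ref{eq_round}) for $A(K)$. \hfill $\square$

\section{Two bodies with one radial profile}
\label{sec4}

We now construct two random convex bodies whose volumes differ, while their samples look the same.
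Both are obtained by intersecting $B$ with many randomly oriented convex bodies of revolution.
We first describe the bodies of revolution that are available. Let $\varphi$ be the standard gaussian density on the line,
and let $G(t) = \int_t^{\infty} \varphi$. The function $G$ is log-concave, and for $t > 0$ it satisfies the familiar bounds
\begin{equation} \label{eq_mills}
\frac{t}{1 + t^2} \, \varphi(t) \leq G(t) \leq e^{-t^2/2}, \qquad \qquad G(t) \geq c \, e^{-0.51 t^2}.
\end{equation}

\begin{lem} \label{lem_convex}
Let $T \geq 1$ and $1/2 \leq r_0 < 1$. Let $u : [r_0, 1] \to [-2T, -1]$ be a smooth convex function with $u'(r_0) \geq 10 T$.
Define $h : (0,1] \to (0, \infty)$ by
$$ G(h(r)) = e^{u(r)} \quad (r_0 \leq r \leq 1), \qquad \qquad h(r) = \frac{r_0 h(r_0)}{r} \quad (0 < r < r_0). $$
Then $h$ is decreasing, and for every $\theta \in \R^n$ the set
\begin{equation} \label{eq_Ctheta}
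C_{\theta} = \{ 0 \} \cup \left\{ x \in B \setminus \{ 0 \} \, ; \, \langle x, \theta \rangle \leq |x| \, h(|x|) \right\}
\end{equation}
is a convex body with the origin in its interior.
\end{lem}

\textbf{Proof:} The function $\log G$ is concave and decreasing, and so is its inverse. Since $u$ is convex and increasing,
$h$ is concave and decreasing on $[r_0, 1]$. It is positive as $e^{u} < 1/2$, and it is clearly decreasing on $(0, r_0]$.
Put $\rho(r) = r h(r)$. On $[r_0, 1]$ we have $\rho'' = 2 h' + r h'' \leq 0$.

Write $h_0 = h(r_0)$. From (\ref{eq_mills}) and $u \geq -2T$ we get $h_0^2 \leq 4T$.
Since $h' = - u' G(h) / \varphi(h)$, the right derivative of $\rho$ at $r_0$ equals
$$ h_0 - r_0 u'(r_0) \frac{G(h_0)}{\varphi(h_0)} \ \leq \ h_0 \left( 1 - \frac{r_0 u'(r_0)}{1 + h_0^2} \right)
\ \leq \ h_0 \left( 1 - \frac{5T}{1 + 4T} \right) \ \leq \ 0. $$
On $(0, r_0]$ the function $\rho$ is a positive constant, and we extend it continuously to $0$.
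Thus $\rho$ is concave and non-increasing on $[0,1]$, and hence
$x \mapsto \rho(|x|)$ is concave and continuous on $B$. The lemma follows. \hfill $\square$

\medskip
In the rest of this section $n \geq C$, and the parameter $T$ satisfies
\begin{equation} \label{eq_T}
C_0 \log n \leq T \leq n / 32,
\end{equation}
where $C_0 \geq 10$ is a sufficiently large universal constant.
Given $h$ as in Lemma \ref{lem_convex}, let $\theta_1, \theta_2, \ldots$ be independent standard gaussian vectors in $\R^n$,
let $\nu$ be an independent Poisson variable with mean $e^T$, and define the random convex body
\begin{equation} \label{eq_K}
K = B \cap \bigcap_{i=1}^{\nu} C_{\theta_i}.
\end{equation}
A point $x \in B \setminus \{0\}$ lies outside $C_{\theta_1}$ with probability $G(h(|x|))$. Therefore
$$ \P \{ x \in K \} = e^{-\Lambda(|x|)}, \qquad \text{where} \qquad \Lambda(r) = e^T G(h(r)). $$
The function $\Lambda$ is increasing. We associate with $K$ the number $v$ and the radial probability density $q$ given by
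$$ v = \EE \, \Vol(K) = \int_B e^{-\Lambda(|x|)} dx, \qquad \qquad q(x) = \frac{e^{-\Lambda(|x|)}}{v} \quad (x \in B). $$
The next lemma says that a sample of moderate size from $K$ reveals nothing beyond $q$. We write $d_{TV}$ for the
total variation distance, the supremum over events of the difference of their probabilities.

\begin{lem} \label{lem_mix}
Assume (\ref{eq_T}), and suppose that $\Lambda(1) \leq n / 64$. Then
\begin{equation} \label{eq_conc}
\P \left\{ \left| \frac{\Vol(K)}{v} - 1 \right| > e^{-T/8} \right\} \leq 3 e^{-T/4}.
\end{equation}
Moreover, let $N \leq e^{T/10}$, and given $K$ let $X_1, \ldots, X_N$ be independent and uniform in $K$. Then the
unconditional law $\mathcal{M}$ of $(X_1, \ldots, X_N)$ satisfies
$$ d_{TV}(\mathcal{M}, q^{\otimes N}) \leq C e^{-T/40}. $$
\end{lem}

\textbf{Proof:} For $x, y \in B \setminus \{ 0 \}$ put
$$ \kappa(x,y) = e^T \, \P \{ x \notin C_{\theta_1} \text{ and } y \notin C_{\theta_1} \}, $$
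so that $\kappa(x,y) \leq \Lambda(1) \leq n/64$. The points $x_1, \ldots, x_N$ all lie in $K$ with probability
$\exp(-e^T p)$, where $p$ is the probability that at least one of them is outside $C_{\theta_1}$.
By Bonferroni's inequality,
\begin{equation} \label{eq_bonf}
\P \{ x_1, \ldots, x_N \in K \} \leq \exp \Big( - \sum_{i} \Lambda(|x_i|) + \sum_{i < j} \kappa(x_i, x_j) \Big).
\end{equation}

Say that $x$ and $y$ are \emph{separated} if $\langle x, y \rangle \leq |x| |y| / 4$. By the standard bound for spherical
caps \cite[Lemma 2.2]{Ball}, for fixed $x$ the directions $y$ that are not separated from $x$ have normalized
spherical measure at most $e^{-n/32}$.
Suppose that $x$ and $y$ are separated. If both lie outside $C_{\theta_1}$, then
$\langle x / |x| + y / |y|, \theta_1 \rangle > 2 h(1)$, and the left-hand side is a centered gaussian variable of
variance at most $5/2$. Using (\ref{eq_mills}), the bound $G(h(1)) \leq n e^{-T}$ and (\ref{eq_T}), we get
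\begin{equation} \label{eq_kappa}
\kappa(x,y) \leq e^T e^{-0.8 h(1)^2} \leq C e^T G(h(1))^{1.55} \leq C n^{1.55} e^{-0.55 T} \leq e^{-T/2}.
\end{equation}

We apply (\ref{eq_bonf}) to two points. As $q$ is radial,
$$ \frac{\EE \, \Vol(K)^2}{v^2} \leq \iint e^{\kappa(x,y)} q(x) q(y) \, dx \, dy
\leq \exp(e^{-T/2}) + e^{n/64} e^{-n/32} \leq 1 + 3 e^{-T/2}. $$
Now (\ref{eq_conc}) follows from Chebyshev's inequality.

Let $\eta = e^{-T/8}$, and let $\cG$ be the event $\Vol(K) \geq (1 - \eta) v$. Let $\Omega$ be the set of $N$-tuples in which
every two points are separated. On $\cG$ we have $\Vol(K) \geq \frac{1}{2} e^{-n/64} \Vol(B)$. Given such a body $K$,
two of the sample points fail to be separated with probability at most $2 e^{n/64} e^{-n/32}$. Hence
$$ \P \left( \cG \cap \{ (X_1, \ldots, X_N) \notin \Omega \} \right) \leq N^2 e^{-n/64} \leq N^2 e^{-T/2}. $$
For a measurable set $A \subseteq \Omega$, we deduce from (\ref{eq_bonf}) and (\ref{eq_kappa}) that
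\begin{align*}
\P \left( \cG \cap \{ (X_1, \ldots, X_N) \in A \} \right)
& \leq \frac{1}{(1 - \eta)^N v^N} \int_A \P \{ x_1, \ldots, x_N \in K \} \, dx_1 \cdots dx_N \\
& \leq (1 - \eta)^{-N} \exp( N^2 e^{-T/2} ) \, q^{\otimes N}(A).
\end{align*}
Here $N \eta \leq e^{-T/40}$ and $N^2 e^{-T/2} \leq e^{-3T/10}$. Combining the last two displays with (\ref{eq_conc}),
we conclude that $\mathcal{M}(A) \leq q^{\otimes N}(A) + C e^{-T/40}$ for every measurable set $A$. \hfill $\square$

\medskip
Adding a constant to $\Lambda$ changes $v$ and does not change $q$. Convexity does not let us add a constant at
all radii, but Lemma \ref{lem_convex} lets us do so outside a ball that the sample is unlikely to visit.

\begin{prop} \label{prop_lower}
Let $n \geq C$, assume (\ref{eq_T}), and suppose that
\begin{equation} \label{eq_Delta}
e^{-T/10} \ \leq \ \Delta \ \leq \ \frac{n}{80 T} \exp \left( -1 - \frac{5 T^2}{n} \right).
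\end{equation}
Then no estimator based on $N \leq e^{T/10}$ points satisfies
\begin{equation} \label{eq_succ}
\P \left\{ \left| \log \frac{\hat{V}}{\Vol(K)} \right| < \frac{\Delta}{4} \right\} \geq \frac{2}{3}
\qquad \text{for every convex body } K \subset \R^n.
\end{equation}
\end{prop}

\textbf{Proof:} Put
$$ \ell = \log \frac{n}{80 T \Delta}, \qquad \qquad r_0 = 1 - \frac{\ell}{20 T}. $$
By (\ref{eq_T}) and (\ref{eq_Delta}), we have $1 + 5T^2/n \leq \ell \leq T$, and so $1/2 \leq r_0 < 1$. For $j = 0, 1$ define
$$ \Lambda_j(r) = \Delta \left( e^{20 T (r - r_0)} + j \right) \qquad \qquad (r_0 \leq r \leq 1). $$
Then
\begin{equation} \label{eq_Lam}
e^{-T/10} \leq \Lambda_j(r) \leq 2 \Delta e^{\ell} = \frac{n}{40 T} \leq \frac{n}{64}.
\end{equation}
The function $u_j = \log \Lambda_j - T$ is convex, takes values in $[-2T, -1]$, and satisfies
$u_j'(r_0) = 20T / (1 + j) \geq 10 T$. Lemma \ref{lem_convex} and (\ref{eq_K}) thus yield a random convex body $K_j$ whose
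function $\Lambda$ agrees with $\Lambda_j$ on $[r_0, 1]$. Denote by $v_j, q_j$ and $\mathcal{M}_j$ the objects associated with $K_j$,
and write $\eta = e^{-T/8}$.

Since $q_j \leq e^{\Lambda_j(1)} / \Vol(B)$, it follows from (\ref{eq_Lam}) that
\begin{equation} \label{eq_core}
\int_{r_0 B} q_j \ \leq \ e^{\Lambda_j(1)} r_0^n \ \leq \ \exp \left( \frac{n}{40T} - \frac{n \ell}{20 T} \right)
\ \leq \ \exp \left( - \frac{n \ell}{40 T} \right) \ \leq \ \eta.
\end{equation}
On the shell $B \setminus r_0 B$ we have $\Lambda_1 = \Lambda_0 + \Delta$. Hence $q_0$ and $q_1$ have the same conditional
distribution on this shell, and (\ref{eq_core}) gives $d_{TV}(q_0, q_1) \leq \eta$. By Lemma \ref{lem_mix},
\begin{equation} \label{eq_TV}
d_{TV}(\mathcal{M}_0, \mathcal{M}_1) \leq N \eta + C e^{-T/40} \leq \frac{1}{10}.
\end{equation}

The volumes, in contrast, are far apart. Again by (\ref{eq_core}),
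$$ v_0 \geq \int_{B \setminus r_0 B} e^{-\Lambda_0(|x|)} dx = e^{\Delta} \int_{B \setminus r_0 B} e^{-\Lambda_1(|x|)} dx \geq e^{\Delta} (1 - \eta) v_1. $$
Set $w = (1 + \eta) v_1$. As $n$ is large and $\Delta \geq e^{-T/10}$, we have $4 \eta \leq \Delta / 2$, and so
$(1 - \eta) v_0 \geq e^{\Delta - 4 \eta} w \geq e^{\Delta/2} w$. By (\ref{eq_conc}), each of the events
$$ \Vol(K_0) \geq e^{\Delta/2} w \qquad \text{and} \qquad \Vol(K_1) \leq w $$
has probability at least $99/100$. If (\ref{eq_succ}) were true, then the event $\hat{V} > e^{\Delta/4} w$ would have probability at least
$2/3 - 1/100$ for a sample from $K_0$, and at most $1/3 + 1/100$ for a sample from $K_1$. This contradicts (\ref{eq_TV}). \hfill $\square$

\section{Proofs of the main theorems}

\textbf{Proof of Theorem \ref{thm_main}:} We choose the constants in the statement so that $n$ is large and
$L \leq n / 2500$. Note that $L \geq \log n$.

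For the upper bound, take
$$ \delta = \frac{\eps}{4}, \qquad \qquad s = \sqrt{ \frac{L}{n} \log \frac{n}{L} }. $$
Then $1/n \leq s \leq 1/2$. We spend $1000(n+1)^4$ points on the map $A$ of Lemma \ref{lem_round}.
The images under $A$ of the remaining points are independent and uniform in $A(K)$. We apply the estimator of Lemma \ref{lem_test}
to them, and divide its output by the determinant of the linear part of $A$. With probability at least $8/10$, the result lies
between $(1 - \eps) \Vol(K)$ and $\Vol(K)$.

It remains to count the points. The integer $k$ in (\ref{eq_kH}) satisfies $L \leq k \leq 5 L / s$. Therefore
$$ \log \binom{n+k}{k} \leq k \log \left( e + \frac{en}{k} \right) \leq \frac{10 L}{s} \log \frac{n}{L} = 10 \, sn. $$
By (\ref{eq_size}), condition (\ref{eq_N}) holds for an integer $N$ with
$$ \log N \leq 2 \log H + \log \binom{n+k}{k} + C L \leq 18 \, sn + C L. $$
Since $sn = \sqrt{n L \log(n/L)} \geq L$, this proves the right-hand inequality in (\ref{eq_main}).

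For the lower bound, apply Proposition \ref{prop_lower} with
$$ T = \frac{\sqrt{nL}}{5}, \qquad \qquad \Delta = 10 \eps. $$
Condition (\ref{eq_T}) holds for large $n$. As $L \leq n / 2500$, we have $L \leq T / 10$, and so $\Delta \geq e^{-L} \geq e^{-T/10}$.
Using $\log n \leq L$, we also find that for large $n$,
$$ \log \frac{n}{80 T \Delta} = L - \log \left( 160 \sqrt{nL} \right) \geq \frac{L}{3} \geq 1 + \frac{L}{5} = 1 + \frac{5 T^2}{n}. $$
Thus (\ref{eq_Delta}) is satisfied. A relative error of at most $\eps \leq 1/2$ implies that
$|\log (\hat{V} / \Vol(K))| \leq 2 \eps < \Delta / 4$. Hence $N(n, \eps) > e^{T/10}$, which is the left-hand inequality in (\ref{eq_main}).
\hfill $\square$

\medskip
\textbf{Proof of Theorem \ref{thm_gap}:} Let $T = C_0 \log (nN)$, so that $N \leq e^{T/10}$. If $n$ is large and the constant $c$
in the assumption on $N$ is small, then $T \leq \sqrt{n}$ and (\ref{eq_T}) holds. The number $\Delta = e^{-6} n / (80 T)$ is then at least one
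and satisfies (\ref{eq_Delta}). The theorem follows from Proposition \ref{prop_lower}. \hfill $\square$

\medskip
{\bf Remark.} The two sides of (\ref{eq_main}) differ by the factor $\sqrt{\log(n/L)}$. They are of the same order when $\eps$ is
exponentially small in $n$, and we do not know which is correct for a fixed $\eps$. The factor comes from counting all
polynomials of degree $k$ in Lemma \ref{lem_net}, where convexity is not used. We also do not know whether the quantity
$n / \log (nN)$ in Theorem \ref{thm_gap} is of the optimal order. Finally, our upper bound concerns only the number of points.
The estimator searches a family $\cF$ whose size is doubly exponential in $\sqrt{n} \log n$, and we make no claim about efficient computation.

\end{document}
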